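# Recurrence of the random walk on the exclusion process at the critical density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a nearest-neighbor random walk on $\mathbb Z$ driven by the stationary symmetric exclusion process, with an arbitrary local, elliptic and monotone jump rule. We show that the walk is either recurrent or ballistic, and that ballisticity is an open condition on the parameters. In particular the walk is recurrent at its critical density and its escape probability is continuous, which answers questions of Conchon-Kerjan, Kious and Rodriguez. The proof combines barriers and multi-scale renormalization with a decoupling inequality for the exclusion process that holds at the diffusive scale.

## 1 Introduction

A random walk in a static i.i.d. environment on $\mathbb Z$ can be transient with zero speed [Sol], because it meets deeper and deeper traps. For uniformly elliptic i.i.d. environments in dimension $d\ge2$, the recent preprint [Ope] shows that directional transience implies ballisticity. It is natural to ask which behavior prevails when a one-dimensional environment evolves slowly in time. The standard test case is the symmetric exclusion process at density $\rho$, with a walk that jumps to the right with probability $p_\bullet$ from occupied sites and $p_\circ<p_\bullet$ from empty ones. The possibility of transience with zero speed in this environment was raised in [AT], on the basis of simulations.

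Limit theorems were first obtained in perturbative regimes; see for instance [HS]. In [HKT], a law of large numbers was shown for all densities but two, $\rho_-\le\rho_+$, with non-zero speed outside $[\rho_-,\rho_+]$. In [CKR], it was shown that $\rho_-$ and $\rho_+$ both equal the density $\rho_c$ above which the walk has a positive probability $\theta(\rho)$ of never visiting $-1$. These methods were extended to environments with a drift in [CP], where an exceptional density remains as well.

All three works compare the environment with one of slightly different density, so they do not determine the behavior at $\rho_c$ itself. In [CKR, Section 1.2.2], the authors ask whether the walk is recurrent or transient at $\rho_c$, and whether $\theta$ is continuous there. The answer was known only for $p_\circ=1-p_\bullet$, where recurrence follows from symmetry and the zero-one law of [OdS].

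In the present paper we answer both questions for all parameters (Theorem 2.2). More generally, we show that transience implies ballisticity for every local, elliptic and monotone jump rule (Theorem 2.1). The proofs do not use the results of [HKT] or [CKR].

Our starting point is the idea behind [All], which builds on [BHT]. One couples the walks from all starting points so that each sample path is a barrier for the others. A multi-scale renormalization then shows that useful barriers cannot be avoided. In [All], ballisticity is assumed and barriers produce an asymptotic direction. Here transience supplies the barriers, and ballisticity is the conclusion. We also follow [All] in using a spatial coordinate as a clock, through hitting times of lines (Section 4.3). The plan of treating a critical point by a finite-size criterion comes from percolation; see [BG].

There are two obstacles. The first is that transience comes with no rate, while the available decoupling inequalities need room. The one in [HKT] rules out that some particle visits both boxes, so the distance between boxes of height $T$ must be much larger than $\sqrt T$. The one in [BT] changes the density. We prove an inequality at fixed density, for boxes whose separation is a constant multiple of the diffusive scale (Proposition 3.3). It gives the exponent $4/3$ where independence would give $2$, which is enough to renormalize. The second obstacle is that a transient walk could a priori be subdiffusive, or be swept back over diffusive distances in a very short time. Section 5 excludes both.

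**Outline of the paper.** Section 2 defines the model and states the results. Section 3 gathers the tools. In Section 4 we introduce the finite-size criterion, reduce the theorems to three lemmas, and show that the criterion implies ballisticity. In Section 5 we show that transience implies the criterion. Section 6 proves the decoupling inequality and is independent of Sections 4 and 5. Section 7 lists what remains open, and Section 8 returns to the two-parameter model.

**Conventions.**
- We write $\mathbb N=\{0,1,\dots\}$ and $o=(0,0)$. Space is horizontal and time is vertical. A box is a product of two compact intervals in $\mathbb R\times\mathbb R_+$.
- Positive constants $c,C$ may change from line to line, while indexed constants are fixed. Unless stated otherwise, they depend only on the numbers $\gamma$, $R$ and $\lambda$ introduced below.

## 2 Framework

### 2.1 Environment

Fix $\gamma>0$. Each edge of $\mathbb Z$ carries an independent Poisson clock of rate $\gamma$. Place a label $x$ at each site $x$, and exchange the labels at the ends of an edge whenever its clock rings. The position $\xi^x_t$ of label $x$ is then a continuous-time simple random walk.

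Let $(\eta_0(x))_{x\in\mathbb Z}$ be i.i.d. Bernoulli variables of mean $\rho\in(0,1)$, independent of the clocks. The exclusion process is defined by $\eta_t(\xi_t^x)=\eta_0(x)$. Its law is invariant under space and time shifts.

### 2.2 Random walk

Fix $R\in\mathbb N$. Let $\mathcal P$ be the set of non-decreasing functions $p:\{0,1\}^{\{-R,\dots,R\}}\to(0,1)$, with the supremum norm. Given $\eta$, the walk $X$ starts at $X_0=0$. At each time $n\in\mathbb N$, it jumps to the right with probability $p\big((\eta_n(X_n+z))_{|z|\le R}\big)$, and to the left otherwise. We write $\mathbb P$ for the annealed law and set
$$\theta(\rho,p)=\mathbb P(\forall n,\ X_n\ge0).$$

**Theorem 2.1 (Recurrence or ballisticity).** *For every $(\rho,p)\in(0,1)\times\mathcal P$, exactly one of the following holds.*

- $(+)$ *There is $v>0$ such that $\liminf X_n/n\ge v$ almost surely.*
- $(-)$ *There is $v>0$ such that $\limsup X_n/n\le -v$ almost surely.*
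- $(0)$ *Almost surely, $\limsup X_n=+\infty$ and $\liminf X_n=-\infty$.*

*Each of the cases $(+)$ and $(-)$ holds on an open subset of $(0,1)\times\mathcal P$. Case $(+)$ holds if and only if $\theta>0$, and $\theta$ is continuous on $(0,1)\times\mathcal P$.*

The model of the introduction is the case $R=0$, $p(0)=p_\circ$, $p(1)=p_\bullet$. For fixed $p$, we set as in [CKR]
$$\rho_c=\sup\{\rho\in(0,1):\theta(\rho,p)=0\},\qquad\sup\emptyset=0.$$

**Theorem 2.2 (Recurrence at criticality).** *Let $p\in\mathcal P$ be such that $\rho_c\in(0,1)$. At density $\rho_c$, the walk almost surely visits every site infinitely often. Moreover $\theta(\rho,p)\to0$ as $\rho\downarrow\rho_c$.*

**Remark 2.3.** Reflecting space and exchanging particles with holes turns $X$ into $-X$. It turns $(\rho,p)$ into $(1-\rho,\tilde p)$, where $\tilde p(\eta)=1-p\big((1-\eta(-z))_{|z|\le R}\big)$. This is a homeomorphism of $(0,1)\times\mathcal P$ that exchanges $(+)$ and $(-)$.

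### 2.3 Construction and coupling

Let $\mathbb L=\{(x,n)\in\mathbb Z\times\mathbb N: x+n\text{ even}\}$. Let $(U_w)_{w\in\mathbb L}$ be i.i.d. uniform variables on $[0,1]$, independent of $\eta_0$ and the clocks. The *arrow* $\omega(x,n)$ equals $+1$ if $U_{(x,n)}\le p\big((\eta_n(x+z))_{|z|\le R}\big)$, and $-1$ otherwise. For $w=(x,t)\in\mathbb L$, define
$$X_t^w=x,\qquad X^w_{n+1}=X_n^w+\omega(X^w_n,n)\quad(n\ge t).$$
We take $X=X^o$. From now on, a *walk* is any of the $X^w$. The law of the arrows is invariant under shifts by elements of $\mathbb L$.

An event is *supported* by a box if it depends only on the arrows in that box. It is *decreasing* if it is preserved when arrows are changed from $+1$ to $-1$.

**Fact 2.4.** *The probability of an event supported by a box is continuous in $(\rho,p)$.*

*Proof.* Use the same clocks and uniform variables for $(\rho,p)$ and $(\rho',p')$, and couple the initial configurations monotonically. A given arrow differs with probability at most $(2R+1)|\rho-\rho'|+\|p-p'\|_\infty$, and a box contains finitely many arrows. ∎

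## 3 Key properties and tools

### 3.1 Barrier property

Our walks always move upwards, so they cannot go around each other. The barrier property of [All] therefore takes the simple form used in [BHT].

**Fact 3.1 (Barrier property).** *If two walks satisfy $Y_t\le Y'_t$, then $Y_n\le Y_n'$ for all $n\ge t$. This remains true if $Y'$ follows arrows $\omega'\ge\omega$.*

*Proof.* The difference $Y'_n-Y_n$ is even and changes by at most $2$ at each step. It cannot decrease when it is zero. ∎

The next lemma is the discrete-time version of the zero-one law of [OdS]. We include the short proof.

**Lemma 3.2.** *If $\theta>0$, then $X_n\to+\infty$ almost surely. If $\theta=0$, then $\inf_nX_n=-\infty$ almost surely.*

*Proof.* Let $\kappa>0$ be the minimum of $p$ and $1-p$. Assume $\theta>0$. The construction is ergodic under even spatial shifts. Hence, almost surely, there is an even $x\le0$ such that $X^{(x,0)}$ never goes below $x$. By Fact 3.1, $X$ is bounded below. Given $\eta$ and its past, $X$ makes $r$ consecutive left steps with probability at least $\kappa^r$. So, almost surely, if it visits some site infinitely often, it is unbounded below. This gives $X_n\to+\infty$.

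For the second statement, forcing $r$ initial right steps gives
$$\theta\ge\kappa^r\,\mathbb P(\forall n\ge r,\ X^{(r,r)}_n\ge0)=\kappa^r\,\mathbb P(\inf_n X_n\ge-r).\qquad∎$$

### 3.2 Decoupling at the diffusive scale

We fix $\lambda\in(0,1/2)$ and assume from now on that $\rho\in[\lambda,1-\lambda]$. The following proposition is proved in Section 6. Its constants do not depend on $p$.

**Proposition 3.3 (Decoupling).** *There exist an integer $K_0\ge1$ and $C_0\ge1$ with the following property. Let $T\ge1$, and let $A,A'$ be events supported by boxes $B,B'$. Assume one of the following.*

- (H) *The events are decreasing, the boxes lie in a common horizontal strip of height $T$, and their horizontal distance is at least $K_0\sqrt T$.*
- (V) *Both boxes have width at most $4\sqrt T$ and height at most $T$, and their vertical distance is at least $K_0T$.*

*Then*
$$\mathbb P(A\cap A')\le C_0\Big(\max\big(\mathbb P(A),\mathbb P(A')\big)^{4/3}+e^{-T^{1/9}}\Big).$$

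### 3.3 The renormalization scheme

We use the same scheme four times. First, barriers show that a bad event at one scale forces two well-separated bad events at the previous scale. Next, Proposition 3.3 and a union bound give a recursion for the probabilities. Finally, we iterate from a suitable first scale. We fix
$$d=(K_0+1)^2+4,\qquad K=2d^2,\qquad C_1=25K^8C_0,\qquad\varepsilon_0=(2C_1)^{-12},$$
so that
$$C_1x^{4/3}\le\tfrac12x^{5/4}\le\tfrac12x\qquad\text{for }0\le x\le\varepsilon_0.\tag{1}$$
We also fix $\ell_*$ such that $\exp(-\ell_*^{2/9})\le\varepsilon_0^{4/3}$.

## 4 A finite-size criterion

### 4.1 Definitions and main results

Throughout, $L$ and $\ell$ are positive even integers.

**Definition 4.1.** Let $w=(x,t)\in\mathbb L$.

- For $T>0$, the *slowdown* event $\mathcal S_w(L,T)$ is the complement of the event that $X^w$ reaches $x+L$ by time $t+T$ without having visited $x-L$.
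- For $x,t,T$ even, the *backward crossing* $\mathcal C_w(L,T)$ is the event that, for some even $s\in[t,t+T]$, the walk $X^{(x+L,s)}$ visits $x$ by time $t+T$. We set $\varphi(L,T)=\mathbb P(\mathcal C_o(L,T))$.

Both events are decreasing, by Fact 3.1. The first is supported by $[x-L,x+L]\times[t,t+T]$. The second is supported by $[x,x+L]\times[t,t+T]$, as one sees by restarting the walk at its last visit to $x+L$ before it hits $x$.

Note that $\mathcal C_w(L,T)$ occurs as soon as some walk goes from $[x+L,\infty)$ to $(-\infty,x]$ during $[t,t+T]$. In particular $\varphi$ is non-increasing in $L$ and non-decreasing in $T$.

**Definition 4.2.** A point $w\in 2\mathbb Z\times2\mathbb N$ is *$\ell$-bad* if $\mathcal S_w(2\ell,\ell^2)\cup\mathcal C_{w+(\ell,0)}(\ell,\ell^2)$ occurs, and *$\ell$-good* otherwise. We set $u(\ell)=\mathbb P(o\text{ is $\ell$-bad})$.

The event that $(x,t)$ is bad is decreasing and supported by $[x-2\ell,x+2\ell]\times[t,t+\ell^2]$. A good point provides a barrier. Indeed, if $(x,t)$ is $\ell$-good, then every walk $Y$ with $Y_t\ge x$ satisfies
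$$Y_n>x-2\ell\ \text{ for }t\le n\le t+\ell^2,\qquad Y_{t+\ell^2}>x+\ell.\tag{2}$$

The theorems follow from three lemmas.

**Lemma 4.3.** *If $\theta>0$, then $\liminf_{\ell\to\infty}u(\ell)=0$.*

**Lemma 4.4.** *Assume that $u(\ell)\le\varepsilon_0$ for some $\ell\ge\ell_*$. Then there are $\alpha,C_2>0$, depending only on $\ell,\gamma,R,\lambda$, such that for all $n$,*
$$\mathbb P(\exists m\ge n,\ X_m\le\sqrt m)\le C_2e^{-n^\alpha}.\tag{3}$$

**Lemma 4.5.** *Estimate (3) implies $(+)$.*

*Proof of Theorem 2.1.* Assume $\theta(\rho,p)>0$ and take $\lambda<\min(\rho,1-\rho)$. By Lemma 4.3, $u(\ell)<\varepsilon_0$ for some $\ell\ge\ell_*$. By Fact 2.4, this inequality holds on a neighborhood of $(\rho,p)$. On that neighborhood, (3) holds with uniform constants, and $(+)$ holds by Lemma 4.5. Conversely, $(+)$ implies $\theta>0$ by Lemma 3.2. So $(+)$ is an open condition, equivalent to $\theta>0$.

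By Remark 2.3, $(-)$ is an open condition, equivalent to $\mathbb P(\forall n,\ X_n\le0)>0$. If neither case holds, Lemma 3.2 applied to $X$ and to $-X$ gives $(0)$.

Finally, $\theta$ is the decreasing limit of the continuous functions $\mathbb P(\forall m\le n,\ X_m\ge0)$. It is therefore upper semicontinuous, hence continuous where it vanishes. Near a point where $\theta>0$, the convergence is uniform by (3). ∎

*Proof of Theorem 2.2.* The density $\rho_c$ is in the closure of $\{\rho:\theta(\rho,p)=0\}$, so it does not satisfy the open condition $(+)$. Every $\rho>\rho_c$ satisfies $(+)$, so $\rho_c$ does not satisfy the open condition $(-)$ either. Hence $(0)$ holds and $\theta(\rho_c,p)=0$. The last statement follows from the continuity of $\theta$. ∎

### 4.2 Propagation of the criterion: proof of Lemma 4.4

**Link between scales $\ell$ and $K\ell$.** We first show that for every $\ell$,
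$$u(K\ell)\le C_1\big(u(\ell)^{4/3}+e^{-\ell^{2/9}}\big).\tag{4}$$
Consider the grid of points $w_{i,j}=(i\ell,j\ell^2)$ with $|i|\le2K^2$ and $0\le j<K^2$. It has at most $5K^4$ points. Call two of them *distant* if $\max(|i-i'|,|j-j'|)\ge d$.

Proposition 3.3 applies to the events that two distant points are $\ell$-bad. If $|j-j'|>K_0$, then (V) holds with $T=\ell^2$. Otherwise the horizontal distance is at least $(K_0+1)^2\ell$, and (H) holds with $T=(K_0+1)\ell^2$. It is thus enough to show that $o$ is $K\ell$-good when no two distant points are $\ell$-bad. Assume this, so that at most $d$ rows contain a bad point.

Let $0\le i\le2K$ and $0\le j\le K^2$, and let $Y$ be a walk with $Y_{j\ell^2}\ge i\ell$. We claim that
$$Y_n>(i-d^2-2)\ell\ \text{ for } j\ell^2\le n\le K^2\ell^2,\qquad Y_{K^2\ell^2}\ge(i+K^2-j-d^2)\ell.\tag{5}$$
Set $i_j=i$. For $j\le r<K^2$, set $i_r'=i_r$ if $w_{i_r,r}$ is good and $i'_r=i_r-d$ otherwise, and let $i_{r+1}=i_r'+1$. The second option is used at most $d$ times, so all indices stay in $[i-d^2,i+K^2]$, inside the grid. Each $w_{i'_r,r}$ is good, since a point distant from a bad point is good. By (2) and induction, $Y_{r\ell^2}\ge i_r\ell$, and $Y>(i'_r-2)\ell$ during row $r$. This proves (5).

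Taking $Y=X$ and $i=j=0$ in (5) shows that $\mathcal S_o(2K\ell,K^2\ell^2)$ does not occur.

Now let $Y$ start at $(2K\ell,s)$, with $j\ell^2\le s\le(j+1)\ell^2$ and $0\le j<K^2$. Choose $i\in\{2K-2,\,2K-2-d\}$ such that $w_{i,j}$ is good. The interval $[(i+1)\ell,(i+2)\ell]$ is not crossed backwards during row $j$, so $Y>(i+1)\ell$ up to time $(j+1)\ell^2$. By (5), from then until time $K^2\ell^2$,
$$Y_n>(2K-d^2-d-3)\ell\ge K\ell.$$
So $\mathcal C_{(K\ell,0)}(K\ell,K^2\ell^2)$ does not occur either. This proves (4).

**Induction.** Let $\ell$ be as in the lemma, and set $\ell_k=K^k\ell$ and $\varepsilon_k=\varepsilon_0^{(5/4)^k}$. Since $K^{2/9}\ge5/4$, we have $\exp(-\ell_k^{2/9})\le\varepsilon_k^{4/3}$. If $u(\ell_k)\le\varepsilon_k$, then (4) and (1) give $u(\ell_{k+1})\le2C_1\varepsilon_k^{4/3}\le\varepsilon_{k+1}$. Hence $u(\ell_k)\le\varepsilon_k$ for all $k$.

**Interpolation.** With probability at least $1-K^4\varepsilon_k$, the points $(i\ell_k,i\ell_k^2)$ with $0\le i<K^4$ are all $\ell_k$-good. Then (2) gives $X_m>(i-2)\ell_k$ for $i\ell_k^2\le m\le(i+1)\ell_k^2$. For $i\ge K^2$ we have $i-2\ge\sqrt{i+1}$, so $X_m>\sqrt m$ for all $m\in[\ell_{k+1}^2,\ell_{k+2}^2]$.

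For $n$ in this interval, the left side of (3) is therefore at most $K^4\sum_{k'\ge k}\varepsilon_{k'}\le C\varepsilon_k$. This gives (3) for any $0<\alpha<\log(5/4)/(2\log K)$. ∎

### 4.3 Positive speed: proof of Lemma 4.5

Here constants may also depend on $\alpha$ and $C_2$. We observe the walk at its hitting times of vertical lines, so that only horizontal decoupling is needed.

**A crude bound.** Let $L$ be large and let $t$ be the largest even integer not exceeding $L^{1/8}$. Suppose that for each $0\le j<L/2$, the walk from $(2j,jt)$ has advanced by at least $2$ after $t$ steps. By Fact 3.1, $X_{jt}\ge2j$ for $j\le L/2$. So $X$ reaches $L$ by time $tL/2$ without going below $-t$. By (3),
$$\mathbb P\big(\mathcal S_o(L,L^{9/8})\big)\le CL\exp(-cL^{\alpha/8}).\tag{6}$$

**Estimate along a subsequence.** For a large even $L_0$, set
$$l_k=\lfloor L_k^{1/4}\rfloor,\qquad L_{k+1}=l_kL_k,\qquad h_0=L_0^{1/8},\qquad h_{k+1}=h_k+3L_k^{1/8}/l_k.$$
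If $L_0$ is large enough, then $h=\lim h_k\le L_0^{1/4}$. We show that $\sigma_k=\mathbb P(\mathcal S_o(L_k,h_kL_k))$ satisfies $\sigma_k\le L_k^{-60}$. For $k=0$, this follows from (6).

Consider the points $w=(iL_k,s)\in\mathbb L$ with $0\le i<l_k$ and $s\le L_k^{3/2}$. There are at most $L_k^2$ of them. Call $w$ *slow* if $\mathcal S_w(L_k,h_kL_k)$ occurs, and *very slow* if $\mathcal S_w(L_k,L_k^{9/8})$ occurs.

Suppose that no point is very slow, and that no two slow points have $|i-i'|\ge3$. Then at most three columns contain slow points. After its first visit to $iL_k$, the walk $X$ coincides with the walk started from that space-time point. By induction on $i\le l_k$, it reaches $iL_k$ without visiting $-L_k$, in time at most
$$ih_kL_k+3L_k^{9/8}\le h_{k+1}L_{k+1}\le L_k^{3/2}.$$
So $\mathcal S_o(L_{k+1},h_{k+1}L_{k+1})$ does not occur.

For large $L_0$, two slow events with $|i-i'|\ge3$ satisfy (H) with $T=2L_k^{3/2}$. Therefore
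$$\sigma_{k+1}\le C_0L_k^4\big(\sigma_k^{4/3}+e^{-L_k^{1/9}}\big)+CL_k^3\exp(-cL_k^{\alpha/8}).$$
If $\sigma_k\le L_k^{-60}$, the right side is at most $CL_k^{-76}$. For large $L_0$, this is at most $L_k^{-75}\le L_{k+1}^{-60}$, which closes the induction.

**Interpolation.** There are at most $CL_k^4$ points $w=(iL_k,s)\in\mathbb L$ with $0\le iL_k\le s\le L_{k+2}$. By Borel–Cantelli, almost surely for large $k$, none of them satisfies $\mathcal S_w(L_k,hL_k)$.

For such $k$, let $L_{k+1}\le n\le L_{k+2}$, and let $iL_k$ be the largest multiple of $L_k$ visited by time $n$. Then $n<(i+1)hL_k$ and $X_n>(i-1)L_k$. Hence $X_n/n\ge1/h-2/l_k$, and $(+)$ holds with $v=1/h$. ∎

## 5 Transience implies the criterion: proof of Lemma 4.3

In this section we assume $\theta>0$. By Lemma 3.2,
$$b(r):=\mathbb P(\inf_nX_n\le-r)\xrightarrow[r\to\infty]{}0.$$

### 5.1 Ideas of the proof

We have no rate for $b$, so each step of a renormalization may use only a bounded number of barriers. This is why $K_0$ must be a constant in Proposition 3.3.

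We first treat backward crossings. A slow crossing pushes back one of a few walks with deterministic starting points, and a fast crossing contains two crossings that decouple horizontally. We then show that, below the diffusive scale, the displacement of $X$ grows faster than the square root of time. It must therefore reach that scale.

### 5.2 Backward crossings

**Lemma 5.1.** *For positive even $L,T$ and every integer $M\ge1$,*
$$\varphi(2L,MT)\le M\big(\varphi(L,T)+b(L)\big).$$

*Proof.* Suppose that $Y=X^{(2L,s)}$ visits $0$ by time $MT$. Choose $1\le j\le M$ with $(j-1)T\le s\le jT$. If $Y$ visits $L$ by time $jT$, then $\mathcal C_{(L,(j-1)T)}(L,T)$ occurs. Otherwise $Y_{jT}>L$, and $Y$ visits $0$ after time $jT$. By Fact 3.1, $X^{(L,jT)}$ then visits $0$ too, an event of probability $b(L)$. We conclude by summing over $j$. ∎

**Lemma 5.2.** *We have $\varphi(\ell,\ell^2)\to0$ as $\ell\to\infty$.*

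*Proof.* Let $L\ge\sqrt T$. The event $\mathcal C_o(KL,T)$ implies both $\mathcal C_o(L,T)$ and $\mathcal C_{((K-1)L,0)}(L,T)$, and these two events satisfy (H). Combining Proposition 3.3 with Lemma 5.1, we get
$$\varphi(2KL,4K^2T)\le C_1\varphi(L,T)^{4/3}+C_1\big(e^{-T^{1/9}}+b(\sqrt T)\big).\tag{7}$$
Choose an even $T_0$ such that the last term is at most $\varepsilon_0/2$ for all $T\ge T_0$. Set
$$T_k=(2K)^{2k}T_0,\qquad L_k=2(2K)^kT_0,\qquad\varphi_k=\varphi(L_k,T_k).$$
Then $L_k^2=4T_0T_k$, so (7) applies at every scale. Since $L_0>T_0$, we have $\varphi_0=0$. By (7) and (1), $\varphi_k\le\varepsilon_0$ for all $k$, and $\varphi_{k+1}\le\varphi_k/2+o(1)$. Hence $\varphi_k\to0$.

Finally, if $2L_k\le\ell<2L_{k+1}$, then $\ell^2\le MT_k$ with $M=64K^2T_0$. By Lemma 5.1,
$$\varphi(\ell,\ell^2)\le\varphi(2L_k,MT_k)\le M\big(\varphi_k+b(L_k)\big)\longrightarrow0.\qquad∎$$

### 5.3 Reaching the diffusive scale

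Set $q(L,\ell)=\mathbb P(X_{\ell^2}<L)$ and
$$\beta(L)=C_1\Big(b(L)+\sup_{\ell\ge L}\varphi(\ell,\ell^2)+e^{-L^{2/9}}\Big).$$
By Lemma 5.2, $\beta(L)$ decreases to $0$.

**Lemma 5.3.** *If $L\le\ell$, then $q(2KL,K\ell)\le C_1q(L,\ell)^{4/3}+\beta(L)$.*

*Proof.* Consider the grid of points $(iL,j\ell^2)$ with $|i|\le K^2$ and $0\le j<K^2$. It has at most $3K^4$ points. For a grid point $w=(x,t)$, let
$$G_w=\{X^w_{t+\ell^2}<x+L\}\cap\{\forall n\in[t,t+\ell^2],\ |X_n^w-x|<2\ell\}.$$
This event has probability at most $q(L,\ell)$ and is supported by $[x-2\ell,x+2\ell]\times[t,t+\ell^2]$. Consider the following conditions.

1. For no grid point $w=(x,t)$ does $X^w$ ever visit $x-L$.
2. For no grid point $w$ does $\mathcal C_{w+(\ell,0)}(\ell,\ell^2)$ occur.
3. The event $G_w$ does not occur at two grid points with $|j-j'|>K_0$.

By union bounds and case (V) of Proposition 3.3, they all hold with probability at least $1-C_1q(L,\ell)^{4/3}-\beta(L)$. Assume that they do.

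Suppose that $X^w_{t+\ell^2}<x+L$ for a grid point $w$. Since $L\le\ell$, condition 2 prevents $X^w$ from visiting $x+2\ell$ by time $t+\ell^2$. Condition 1 prevents it from visiting $x-2\ell$. So $G_w$ occurs.

By condition 3, in all rows but at most $K_0+1$, every walk started on the grid advances by at least $L$ in $\ell^2$ steps. In the remaining rows it loses less than $L$, by condition 1. Applying Fact 3.1 row by row, we get
$$X_{K^2\ell^2}\ge(K^2-2K_0-2)L\ge2KL.\qquad∎$$

### 5.4 Final proof of Lemma 4.3

Let $0<\varepsilon\le\varepsilon_0$, and let $L_0$ be an even integer with $\beta(L_0)\le\varepsilon/2$. Since $X_n\to+\infty$, there is $m\in\mathbb N$ such that $q(L_0,2^mL_0)\le\varepsilon$. Set
$$L_k=(2K)^kL_0,\qquad\ell_k=2^mK^kL_0.$$
For $k\le m$ we have $L_k\le\ell_k$. By Lemma 5.3, (1) and induction, $q(L_k,\ell_k)\le\varepsilon$ for all $k\le m+1$.

Take $\ell=\ell_{m+1}$, so that $L_{m+1}=2\ell$. The event $\mathcal S_o(2\ell,\ell^2)$ implies $X_{\ell^2}<2\ell$ or $\inf_n X_n\le-2\ell$. Hence
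$$u(\ell)\le q(2\ell,\ell)+b(2\ell)+\varphi(\ell,\ell^2)\le2\varepsilon.$$
Since $\ell\ge L_0$ and $L_0$ can be taken arbitrarily large, the lemma follows. ∎

## 6 Decoupling: proof of Proposition 3.3

Set $f(\eta)=\mathbb P(A\mid\eta)$ and $g(\eta)=\mathbb P(A'\mid\eta)$. The boxes are disjoint, so $\mathbb P(A\cap A')=\mathbb E[fg]$. The functions $f$ and $g$ take values in $[0,1]$. They depend only on $\eta$ in $B$ and $B'$ respectively, widened by $R$ on each side. In case (H) they are non-increasing in $\eta$, because $p$ is non-decreasing. By enlarging $C_0$, we may assume that $T$ is large.

### 6.1 Estimates on labels and currents

The first lemma is Liggett's comparison inequality [Lig, Chapter VIII], with an absorbing set added. The proof is the usual one.

**Lemma 6.1.** *Let $F,W\subseteq\mathbb Z$ and $t\ge0$. Let $E_x$ be the event that $\xi^x$ visits $F$ during $[0,t]$ or that $\xi^x_t\in W$. For every finite $S\subseteq\mathbb Z$,*
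$$\mathbb P\Big(\bigcap_{x\in S}E_x\Big)\le\prod_{x\in S}\mathbb P(E_x).$$

*Proof.* Let $\psi_t(x)=\mathbb P(E_x)$. Then $\psi_t=1$ on $F$, and $\partial_t\psi_t(x)=\gamma\big(\psi_t(x+1)+\psi_t(x-1)-2\psi_t(x)\big)$ off $F$. Call a label of $S$ *alive* until it visits $F$. Let $\Pi_s$ be the product of the $\psi_{t-s}(\xi^x_s)$ over the labels alive at time $s$.

If the labels moved independently, $\Pi$ would have zero drift. The true drift differs only through edges $\{y,y+1\}$ whose two ends carry alive labels. For independent labels, the jumps across such an edge contribute $\gamma(\psi_{t-s}(y)-\psi_{t-s}(y+1))^2$ times the other factors, which is non-negative. An exchange contributes zero. So $\Pi$ is a bounded supermartingale, and $\mathbb E[\Pi_t]\le\Pi_0$ is the claim. ∎

Let $N_t$ be the number of labels that visit $0$ during $[0,t]$. Its mean is the expected range of $\xi^0$. Hence there is $c_1\ge1$ such that $\mathbb E[N_t]\le c_1\sqrt t$ for $t\ge1$. Take $F=\{0\}$ and $W=\emptyset$ in Lemma 6.1, and expand $e^{\mu N_t}=\prod_x\big(1+(e^\mu-1)\mathbf 1_{E_x}\big)$. For $\mu\ge0$ and $t\ge1$, we get
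$$\mathbb E[e^{\mu N_t}]\le\exp\big((e^\mu-1)c_1\sqrt t\big),\qquad\text{and so}\qquad\mathbb P(N_t\ge3c_1\sqrt t)\le e^{-\sqrt t}.\tag{8}$$

The next proof uses the classical representation of the current by labels; see [DF].

**Lemma 6.2.** *Let $\zeta$ be an exclusion process whose initial values are independent, with means in $[\rho-\varepsilon,\rho]$. Let $J_t$ be the net number of particles that cross a given edge from left to right during $[0,t]$. For all $T\ge1$ and $m>0$,*
$$\mathbb P\Big(\sup_{t\le T}|J_t|\ge m+3c_1\varepsilon\sqrt T\Big)\le Ce^{-cm^2/\sqrt T}+Ce^{-cT^{1/8}}.$$

*Proof.* We may take the edge to be $\{0,1\}$, so that
$$J_t=\sum_x\zeta_0(x)\big(\mathbf 1_{\xi_t^x\ge1}-\mathbf 1_{x\ge1}\big).$$
Define $\tilde J_t$ by the same formula, with $\zeta_0(x)-\mathbb E[\zeta_0(x)]$ in place of $\zeta_0(x)$.

For $s<t$, the number of labels that are left of the edge at time $s$ and right of it at time $t$ equals the number that do the opposite. All these labels visit $0$ during $[s,t]$. Hence $|J_t-\tilde J_t|\le\varepsilon N_T$ for $t\le T$. By (8), it is enough to bound $\mathbb P(\sup_{t\le T}|\tilde J_t|\ge m)$. Up to changing the constants, we may assume that $T=2^k$ and $m\ge T^{1/4}$.

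Condition on the clocks, apply Hoeffding's lemma, and then use (8). For $|\mu|\le1$ and $t-s\ge1$, this gives
$$\mathbb E\big[e^{\mu(\tilde J_t-\tilde J_s)}\big]\le\mathbb E\big[e^{\mu^2N_{t-s}/4}\big]\le e^{c_1\mu^2\sqrt{t-s}}.$$
Hence $\mathbb P(|\tilde J_t-\tilde J_s|\ge r)\le2e^{-cr^2/\sqrt{t-s}}+2e^{-r/2}$.

For $0\le j\le k$, apply this to the $2^j$ dyadic intervals of length $2^{-j}T$, with $r_j=2^{-j/8}m/30$. The probability that one of these increments reaches its threshold is at most
$$\sum_{j\ge0}2^{j+1}\exp\big(-c\,2^{j/4}m^2/\sqrt T\big)+4Te^{-T^{1/8}/60}\le Ce^{-cm^2/\sqrt T}+Ce^{-cT^{1/8}}.$$
If none does, then $|\tilde J_n|\le\sum_jr_j<m/2$ at all integer times $n\le T$. Finally, $\tilde J$ moves by at most $2$ at each ring of the edge. The probability that some interval $[n,n+1]\subseteq[0,T]$ contains at least $m/4$ rings is at most $CTe^{-T^{1/4}/4}$. ∎

### 6.2 Vertical separation

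We use hypercontractivity in the following form, which is the case $q=3$ of the General Hypercontractivity Theorem in [OD, Chapter 10]. For finite $S\subseteq\mathbb Z$, let
$$\chi_S(\eta)=\prod_{x\in S}\frac{\eta(x)-\rho}{\sqrt{\rho(1-\rho)}}.$$
If $\phi=\sum_S\hat\phi(S)\chi_S$ depends on finitely many i.i.d. Bernoulli variables of mean $\rho\in[\lambda,1-\lambda]$, then
$$\sum_S\delta^{|S|}\hat\phi(S)^2\le\|\phi\|_{3/2}^2,\qquad\text{where }\delta=\lambda^{1/3}/2.\tag{9}$$

Assume (V). Let $[t_0,t_1]$ and $[t_2,t_3]$ be the time intervals of $B$ and $B'$, with $t_2-t_1\ge K_0T$. Let $\mathcal G$ and $\mathcal G'$ be the $\sigma$-algebras generated by the clocks in these intervals. Let $W$ be the set of positions at time $t_1$ of the labels that visit the widened box $B$. Let $W'$ be the set of positions at time $t_2$ of the labels that visit the widened box $B'$. These sets are measurable with respect to $\mathcal G$ and $\mathcal G'$ respectively.

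A label that visits a box either is in it at its initial time or visits one of its two extreme sites. By (8), there is a constant $C_3$ such that
$$\max(|W|,|W'|)\le C_3\sqrt T\tag{10}$$
with probability at least $1-4e^{-\sqrt T}$.

The configuration $\eta_{t_1}$ is a $\mathcal G$-measurable permutation of the i.i.d. configuration $\eta_{t_0}$, so it is independent of $\mathcal G$. Hence $(\eta_{t_1},\eta_{t_2})$, $\mathcal G$ and $\mathcal G'$ are independent. Given $\mathcal G$ and $\mathcal G'$, we can write
$$f=\sum_{S\subseteq W}\hat f(S)\chi_S(\eta_{t_1}),\qquad g=\sum_{S'\subseteq W'}\hat g(S')\chi_{S'}(\eta_{t_2}).$$
Let $Q(S,S')=\mathbb E[\chi_S(\eta_{t_1})\chi_{S'}(\eta_{t_2})]$. By orthonormality, this is the probability that the exchanges during $[t_1,t_2]$ carry $S$ onto $S'$. It is symmetric, by time reversal.

We have $\sup_y\mathbb P(\xi^0_t=y)\le C/\sqrt t$. On (10), Lemma 6.1 with $F=\emptyset$ therefore gives
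$$\sum_{S'\subseteq W'}Q(S,S')\le\Big(\frac{CC_3\sqrt T}{\sqrt{K_0T}}\Big)^{|S|}\le\delta^{|S|},$$
provided that $K_0$ is large enough. Likewise $\sum_{S\subseteq W}Q(S,S')\le\delta^{|S'|}$. On (10), the Cauchy–Schwarz inequality and (9) yield
$$\begin{aligned}\mathbb E[fg\mid\mathcal G,\mathcal G']&=\sum_{S,S'}Q(S,S')\hat f(S)\hat g(S')\\&\le\Big(\sum_S\delta^{|S|}\hat f(S)^2\Big)^{1/2}\Big(\sum_{S'}\delta^{|S'|}\hat g(S')^2\Big)^{1/2}\le\mathbb E[f\mid\mathcal G]^{2/3}\,\mathbb E[g\mid\mathcal G']^{2/3},\end{aligned}$$
where we also used $0\le f,g\le1$. By independence and Jensen's inequality,
$$\mathbb P(A\cap A')\le\big(\mathbb P(A)\mathbb P(A')\big)^{2/3}+4e^{-\sqrt T}.$$
This proves the proposition in case (V).

### 6.3 Horizontal separation

Assume (H). A number of particles of order $\sqrt T$ may visit both boxes, so we cannot discard them. Instead we compare $\eta$, on the left, with a process that ignores the right half-line and has slightly fewer particles in a buffer zone. The extra particles of $\eta$ form a barrier that absorbs the harmful discrepancies coming from the right. A change of measure then removes this sprinkling.

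Let $M\ge48c_1$ be a constant to be chosen, and set $D=\lceil M\sqrt T\rceil$. We take $K_0\ge2M+2R+3$. After a shift, and exchanging the two events if needed, $f$ depends on $\eta$ in $(-\infty,-D]\times[0,T]$ and $g$ depends on $\eta$ in $[D+1,\infty)\times[0,T]$. Let $\varepsilon\in(0,\lambda]$. The constants below do not depend on $M$ or $\varepsilon$.

**The coupling.** We now build $\eta$ from independent clocks of rate $\gamma$ on *oriented* edges. When $(x,y)$ rings, a particle at $x$ jumps to $y$ if $y$ is empty. This does not change the law of $\eta$ or of its currents. Define an exclusion process $\zeta$ as follows.

- On $(-\infty,-D]$, $\zeta_0=\eta_0$.
- On $(-D,0]$, $\zeta_0$ is obtained by deleting each particle of $\eta_0$ independently with probability $\varepsilon/\rho$.
- On $[1,\infty)$, $\zeta_0$ consists of fresh Bernoulli variables of mean $\rho$.
- The process $\zeta$ uses the clocks of $\eta$ on edges inside $(-\infty,0]$, and fresh clocks elsewhere.

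Define $\zeta'$ symmetrically with respect to $1/2$, using further fresh randomness. Then $\zeta$ and $\zeta'$ are independent.

For $x\le0$ and $t\le T$, let
$$H_t(x)=\sum_{y\le x}\big(\eta_t(y)-\zeta_t(y)\big).$$
Almost surely, some edge to the left of $-D$ does not ring in either direction during $[0,T]$, and the two processes agree to its left. So the sum has finitely many non-zero terms, and only finitely many rings affect $H$.

The function $H_0$ is non-decreasing, $H_0(-D)=0$, and $H_0(0)$ is binomial with parameters $D$ and $\varepsilon$. Moreover $H_t(x)-H_0(x)$ is the current of $\zeta$ minus the current of $\eta$ through $\{x,x+1\}$.

Let $\mathcal E$ be the event that $H_0(0)\ge\varepsilon D/2$, and that the four currents of $\eta$ and $\zeta$ through $\{-D,-D+1\}$ and $\{0,1\}$ stay in $(-\varepsilon D/8,\varepsilon D/8)$ up to time $T$. We have $3c_1\varepsilon\sqrt T\le\varepsilon D/16$. By a Chernoff bound and Lemma 6.2 with $m=\varepsilon D/16$,
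$$\mathbb P(\mathcal E^c)\le e^{-\varepsilon D/8}+Ce^{-c_2M\varepsilon^2D}+Ce^{-cT^{1/8}}.\tag{11}$$

**The barrier.** We claim that on $\mathcal E$, we have $\eta\ge\zeta$ on $(-\infty,-D]\times[0,T]$. Set $a=\varepsilon D/4$. On $\mathcal E$,
$$H_t(-D)<a<H_t(0)\qquad\text{for all }t\le T.\tag{12}$$
We check, ring by ring, that $x\mapsto\min(H_t(x),a)$ remains non-decreasing on $(-\infty,0]$.

A jump across $\{0,1\}$ changes only $H(0)$, and $\min(H(0),a)$ stays equal to $a$ by (12).

A ring on $\{x,x+1\}$ with $x\le-1$ changes only $H(x)$. If its orientation is $(x,x+1)$, then afterwards each process takes one of the values $(0,0)$, $(0,1)$, $(1,1)$ on these two sites. These three values are totally ordered. So $\eta-\zeta$ does not take opposite signs at $x$ and $x+1$, and $H(x)$ lies between $H(x-1)$ and $H(x+1)$. The other orientation is symmetric. Monotonicity is thus preserved in all cases.

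Since $H_t(-D)<a$, the function $H_t$ itself is non-decreasing on $(-\infty,-D]$. This is the claim.

The same argument applies to $\zeta'$. Since $f$ and $g$ are non-increasing,
$$\mathbb P(A\cap A')\le\mathbb E[f(\zeta)]\,\mathbb E[g(\zeta')]+2\,\mathbb P(\mathcal E^c).\tag{13}$$

**Removal of the sprinkling.** The law of $\zeta$ has density
$$Z=\prod_{-D<x\le0}\Big(1-\varepsilon\,\frac{\eta_0(x)-\rho}{\rho(1-\rho)}\Big)$$
with respect to the law of $\eta$. Each factor is $1$ plus a centered variable bounded by $C\varepsilon$, so its tenth moment is at most $1+C\varepsilon^2$. By Hölder's inequality,
$$\mathbb E[f(\zeta)]=\mathbb E[Zf(\eta)]\le e^{c_3\varepsilon^2D}\,\mathbb P(A)^{9/10},\tag{14}$$
and similarly for $g$. The exponent in (11) carries a factor $M$, and the cost in (14) does not.

Let $z=\max\big(\mathbb P(A),\mathbb P(A'),e^{-T^{1/8}}\big)$. We may assume $z\le1/2$, since otherwise the proposition holds with $C_0=3$. Define $\varepsilon$ by
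$$2c_3\varepsilon^2D=\tfrac7{15}\log(1/z).$$
Then $\varepsilon^2\le CT^{-3/8}$, so $\varepsilon\le\lambda$ for large $T$. Also $\varepsilon D\ge c\sqrt D\ge cT^{1/4}$. By (14), the first term in (13) is at most $z^{9/5-7/15}=z^{4/3}$.

We now fix $M\ge48c_1$ such that $7c_2M/(30c_3)\ge4/3$. Then (11) gives $\mathbb P(\mathcal E^c)\le Cz^{4/3}+Ce^{-cT^{1/8}}$. Altogether,
$$\mathbb P(A\cap A')\le Cz^{4/3}+Ce^{-cT^{1/8}}.$$
This proves case (H), and completes the proof of Proposition 3.3. ∎

## 7 Towards a description of the critical walk

Our results give no information on the size of $X_n$ in case $(0)$. They give no modulus of continuity for $\theta$ at $\rho_c$ either, because the scale produced by Lemma 4.3 is not explicit.

The monotonicity of $p$ was used only for case (H) of Proposition 3.3. A proof of that case for non-monotone functions of $\eta$ would extend Theorem 2.1 to all local elliptic jump rules. We do not have such a proof.

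## 8 Application to the two-parameter model

Let $R=0$ and $0<p_\circ<p_\bullet<1$. By [HKT, Theorem 2.1] and [CKR, Theorem 1.2], for every $\rho\in(0,1)\setminus\{\rho_c\}$ the ratio $X_n/n$ converges almost surely to a non-zero constant with the sign of $\rho-\rho_c$. Theorem 2.2 completes the classification.

**Corollary 8.1.** *For all $\gamma>0$, $0<p_\circ<p_\bullet<1$ and $\rho\in(0,1)$, the walk is recurrent if and only if $\rho=\rho_c$. For no choice of these parameters is it transient with zero speed.*

Every density is critical for some jump rule. Indeed, fix $\rho\in(0,1)$ and $\Delta\in(0,1/2)$, and let $p_\bullet=p_\circ+\Delta$ with $p_\circ\in(0,1-\Delta)$. By comparison with a homogeneous walk, $(-)$ holds for $p_\circ<1/2-\Delta$ and $(+)$ holds for $p_\circ>1/2$. An interval is not the union of two disjoint non-empty open sets, so some $p_\circ$ gives a recurrent walk. For this rule $\rho_c=\rho$. When $\rho\ne1/2$, it is not one of the symmetric models for which recurrence was previously known.
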